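\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{parskip}

\theoremstyle{plain}
\newtheorem*{Theo}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{Defi}{Definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Not}[Theorem]{Notation}
\newtheorem{Exa}[Theorem]{Example}
\newtheorem{Rem}[Theorem]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mat}{Mat}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bZ}{\overline{\mathbb{Z}}}
\newcommand{\bN}{\overline{\mathbb{N}}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
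\newcommand{\TL}{\mathrm{TL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ep}{\varepsilon}
\numberwithin{equation}{section}

\title{Irreducible inclusions of simple AF algebras\\ with arbitrary index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We solve the AF algebra version of Jones' problem on the indices of irreducible subfactors. Every real number larger than $4$ is the Watatani index of an irreducible inclusion of simple unital AF algebras, with Temperley--Lieb standard invariant. All these values occur for a single pair of monotracial AF algebras. The construction rests on the description, due to De Commer and Yamashita, of Temperley--Lieb modules and their morphisms in terms of weighted graphs.
\end{abstract}

AMS 2020 \emph{Mathematics subject classification}: 46L37; 46L35; 46L80

\section*{Introduction}

This paper concerns finite index inclusions of approximately finite-dimensional (AF) C$^*$-algebras. We determine the possible values of the index when the algebras are simple and the inclusion is irreducible.

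V.~Jones proved that the index of a subfactor lies in $\{4\cos^2(\pi/n)\mid n\geq 3\}\cup[4,\infty]$, and asked which values occur for \emph{irreducible} subfactors of the hyperfinite II$_1$ factor \cite{Jon}. Without hyperfiniteness all values occur, by a theorem of S.~Popa \cite{Pop1}. The hyperfinite examples in the literature come mostly from finite-dimensional commuting squares \cite{GHJ,Ocn,BC,NP}, and their index is then the squared norm of a finite graph. Such a number is an algebraic integer, and never lies between $4$ and $\|E_{10}\|^2=4.026\ldots$ This gap is expected to persist for all irreducible hyperfinite subfactors, see \cite{Pop2}.

Y.~Watatani carried index theory over to C$^*$-algebras \cite{Wat}, and M.~Izumi developed it for simple ones \cite{Izu1}. Here the counterparts of the hyperfinite factor are the simple AF algebras. Every index occurs for free product algebras \cite{HHP}, which are not nuclear. By work of K.~Kitamura \cite{Kit1}, every index also occurs for Kirchberg algebras, which have no trace. On the nuclear and stably finite side, commuting squares give inclusions of AF algebras (see \cite{CHJ} for the case of fusion categories), and Kitamura has recently constructed quantum symmetries of classifiable C$^*$-algebras, with Temperley--Lieb invariants at integer indices \cite{Kit2}. As far as we know, no irreducible inclusion of simple, nuclear, stably finite C$^*$-algebras was known whose index is transcendental, or lies in the above gap. To state our result, we recall some terminology.

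\begin{Defi}
Let $B\subseteq M$ be a unital inclusion of C$^*$-algebras with a conditional expectation $E\colon M\to B$. A \emph{quasi-basis} is a finite family $(v_i)$ in $M$ such that $\sum_i v_iE(v_i^*T)=T$ for all $T\in M$. The \emph{index} of $E$ is then $\sum_i v_iv_i^*$. The inclusion is \emph{irreducible} if $B'\cap M=\C$. It is of \emph{Temperley--Lieb type} if all relative commutants of $B$ in the Jones tower are generated by $1$ and Jones projections.
\end{Defi}

\begin{Theo}[Theorem~\ref{TheoMain}]
For every real $\lambda>4$ there is an irreducible inclusion $B\subseteq M$ of simple unital AF algebras which has index $\lambda$ and is of Temperley--Lieb type. Moreover, one can arrange either of the following.
\begin{enumerate}
\item The conditional expectation preserves a tracial state of $M$.
\item Both algebras have a unique tracial state, and their isomorphism classes do not depend on $\lambda$.
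\end{enumerate}
\end{Theo}

Thus, for simple AF algebras, irreducibility puts no restriction on the index beyond the one found by Jones (Corollary~\ref{CorValues}). Irreducibility need not pass to weak closures, so the theorem does not decide Jones' original question.

Our starting point is the work of K.~De Commer and M.~Yamashita \cite{DY} on quantum homogeneous spaces for $SU_q(2)$. They used the universal property of the Temperley--Lieb category to identify its module C$^*$-categories with graphs carrying a \emph{fair and balanced cost}, and module functors with families of unitaries satisfying quadratic equations. For $q$ near $1$ very few graphs are available \cite[Theorem~4.3]{DY}, but the half-line $A_\infty$ always is. We place a UHF algebra at each vertex of the half-line, and let the sizes of these algebras decay geometrically. The decay allows us to add up infinitely many module functors, so that every vertex is mapped to every other vertex in a single step. The resulting algebras are not AF. We enlarge them by an amalgamated free product, which keeps them nuclear and makes the inductive limit simple. The limit is then recognized as an AF algebra by the classification theorem.

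Infinite sums of functors with continuous multiplicities were used for von Neumann algebras by Hayashi and Yamagami \cite{HY}, see also \cite{Izu2}. Our free product is modelled on Denjoy's blowing up of an orbit, cf.~\cite{Put}, and uses excision of pure states \cite{AAP}.

The paper is organized as follows. The \emph{first section} collects the results that we quote. In the \emph{second section}, we attach an inclusion of index $\lambda$ to certain algebras of sequences, and show that simple limits of such inclusions are of Temperley--Lieb type. The \emph{third section} treats the amalgamated free product. In the \emph{fourth section} we construct our algebras of sequences by induction, and in the \emph{fifth section} we embed each inclusion into the next one. In the \emph{sixth section}, we compute the $K$-theory and the traces of the limit, and prove the theorem.

\section{Preliminaries}

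We fix $\lambda>4$ and write $\lambda=\delta^2$, where $\delta=q+q^{-1}$ and $0<q<1$. We put $[n]=(q^{-n}-q^n)/(q^{-1}-q)$ and $d_x=[x+1]$. The half-line has vertex set $\N=\{0,1,\ldots\}$, and $x\sim z$ means that $x,z\in\N$ and $|x-z|=1$. The edge from $x$ to $z$ is given the cost $W(x,z)=d_z/d_x$. This cost is fair and balanced in the sense of \cite{DY}:
\begin{equation}\label{EqFair}
\sum_{z\sim x}W(x,z)=\delta,\qquad W(x,z)W(z,x)=1.
\end{equation}
We also put $W(0,-1)=0$.

Let $\bZ=\Z\cup\{+\infty\}$ and $\bN=\N\cup\{+\infty\}$. Thus $C_0(\bZ)$ consists of the sequences which vanish at $-\infty$ and converge at $+\infty$. The characteristic function of $\bN$ is denoted by $\chi$.

We write $\cQ$ for the universal UHF algebra and $\tr$ for its tracial state. We put $\cD=\cQ\otimes\cK$, and fix a trace $\Tr$ on $\cD$ and a projection $p\in\cD$ with $\Tr(p)=1$. By Elliott's theorem \cite{Ell}, each positive rational number is the factor by which some automorphism of $\cD$ scales $\Tr$. Multiplier algebras are denoted by $\cM(\,\cdot\,)$.

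If $E\colon M\to B$ has index $\lambda$, we denote the Jones tower by $B=M_0\subseteq M=M_1\subseteq M_2\subseteq\cdots$, see \cite{Wat}. As a $B$-bimodule, $M_k$ is the $k$-fold tensor power of $M$ over $B$. The Jones projections $e_1,\ldots,e_{k-1}$ generate a unital subalgebra $\TL_k\subseteq B'\cap M_k$. Since $\lambda>4$, its dimension is the Catalan number $C_k$ \cite{GHJ}. This is also the number of closed walks of length $2k$ on the half-line which start at $0$.

\begin{Lem}\label{LemSquare}
Let $E\colon M\to B$ and $E'\colon M'\to B'$ have index $\lambda$. Suppose that $M\subseteq M'$ and $B\subseteq B'$ unitally, and that $E'$ extends $E$. Then a quasi-basis for $E$ is one for $E'$.
\end{Lem}

\begin{proof}
The element $\sum_i v_ie_1v_i^*\in M_2'$ is a projection. The dual expectation is faithful and sends it to $\lambda^{-1}\sum_i v_iv_i^*=1$. So the projection equals $1$, which is the assertion.
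\end{proof}

It follows that the first Jones tower embeds into the second, with the same Jones projections. An inductive limit along such embeddings again has index $\lambda$, and its tower is the limit of the towers.

We say that a C$^*$-algebra is in the \emph{bootstrap class} if it is separable, nuclear and satisfies the UCT. This class is closed under countable inductive limits, tensor products, direct summands, Morita equivalence, crossed products by $\Z$, and $KK$-equivalence among separable nuclear algebras \cite{Bla}. The property of being $\cQ$-stable passes to corners and inductive limits \cite{TW}. We need two deeper results.

\begin{Theorem}[Thomsen \cite{Tho}]\label{TheoThomsen}
Let $G=F_1*_{H}F_2$ be a full amalgamated free product, and assume that all four algebras are separable and nuclear. Then for every separable $Y$ there is a six-term exact sequence
\[
\cdots\to KK^*(G,Y)\to KK^*(F_1,Y)\oplus KK^*(F_2,Y)\to KK^*(H,Y)\to\cdots,
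\]
in which the two maps shown are the pair of restrictions and the difference of the restrictions.
\end{Theorem}

Thomsen obtains the sequence in $E$-theory whenever $H$ is nuclear, and $E$-theory agrees with $KK$-theory when the first variable is nuclear.

\begin{Theorem}\label{TheoAF}
Let $L$ be a simple, unital, $\cQ$-stable algebra in the bootstrap class with $K_1(L)=0$. Suppose that $L$ has a tracial state, and that its tracial states are separated by $K_0(L)$. Then $L$ is AF, and a nonzero class in $K_0(L)$ is positive if and only if it is strictly positive on all tracial states.
\end{Theorem}

\begin{proof}
The statement about the order is strict comparison \cite{Ror}. Let $T$ be the trace simplex. The image of $K_0(L)$ in $\mathrm{Aff}(T)$ is a rational subspace which contains $1$ and separates points, so it is dense. Hence $K_0(L)$ is a simple dimension group with state space $T$. By \cite{EHS}, some simple unital AF algebra has the same Elliott invariant as $L$. Finally, simple unital $\mathcal{Z}$-stable algebras in the bootstrap class are classified by this invariant \cite{GLN,EGLN,TWW,CETWW}.
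\end{proof}

\section{Inclusions from the weighted half-line}

\begin{Def}\label{DefSystem}
A \emph{system} is a triple $(D,A,e)$ of the following kind.
\begin{enumerate}
\item $D$ is a C$^*$-algebra isomorphic to $\cD$, with a trace $\Tr$ which maps $K_0(D)$ onto $\Q$.
\item $A\subseteq\ell^\infty(\Z,D)$ is a separable C$^*$-subalgebra which contains $c_0(\Z,D)$ and whose elements vanish at $-\infty$. It satisfies $\beta(A)=A$, where $\beta(f)(x)=f(x+1)$.
\item $e\in A$ is a projection which generates the ideal $A_+=\chi A$.
\end{enumerate}
We write $A_\infty=A/c_0(\Z,D)$.
\end{Def}

Note that $A$ is a module over $C_0(\bZ)$, and that $e(x)\neq0$ exactly when $x\geq0$. We index $2\times2$ matrices by signs $\ep=\pm1$.

\begin{Not}
Given a system, define $\alpha\colon A_+\to\Mat_2(A_+)$ by letting $\alpha(f)$ be diagonal, with $\alpha(f)_{\ep\ep}(x)=\chi(x)f(x+\ep)$. Put
\[
B=eAe,\quad M=\alpha(e)\Mat_2(A)\alpha(e),\quad L=(e\oplus\alpha(e))\Mat_3(A)(e\oplus\alpha(e)).
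\]
So $B$ and $M$ are complementary corners of $L$, and $L$ is Morita equivalent to $A_+$. We regard $B$ as a unital subalgebra of $M$ by means of $\alpha$. For $T\in M$ and $z,z'\sim x$, we write $T(x)_{zz'}\in e(z)De(z')$ for the entry of $T(x)$ with signs $z-x$ and $z'-x$. Define $E\colon M\to B$ by
\[
E(T)(z)=\delta^{-1}\sum_{x\sim z}W(z,x)\,T(x)_{zz}.
\]
\end{Not}

The sequence $E(T)$ belongs to $A$, because $W(z,z\pm1)$ converges as $z\to\infty$. By the first identity in \eqref{EqFair}, $E$ is a conditional expectation.

\begin{Prop}\label{PropIndex}
The conditional expectation $E$ has index $\lambda$.
\end{Prop}

\begin{proof}
Put $e_\ep=\alpha(e)_{\ep\ep}$. This projection generates the ideal $\chi_\ep A$, where $\chi_\ep(x)=\chi(x)\chi(x+\ep)$. So for each pair of signs $\ep,\eta$ there are finitely many $u_k\in e_\ep Ae_\eta$ with $\sum_k u_ku_k^*=\chi_\eta e_\ep$. Let $v_{\ep\eta k}\in M$ have the single nonzero entry
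\[
x\mapsto(\delta W(x,x+\eta))^{1/2}u_k(x)
\]
in position $(\ep,\eta)$. For $T\in M$, the only nonzero entry of $v_{\ep\eta k}\,\alpha(E(v_{\ep\eta k}^*T))$ is in that position. Its value at a vertex $x$ with $\chi_\eta(x)=1$ is
\[
W(x,x+\eta)W(x+\eta,x)\,u_k(x)u_k(x)^*\,T_{\ep\eta}(x).
\]
As the cost is balanced, the sum over $k$ is $T_{\ep\eta}(x)$. So we have a quasi-basis. As the cost is fair, $\sum v_{\ep\eta k}v_{\ep\eta k}^*=\delta^2\alpha(e)$.
\end{proof}

Let $\rho_z\in B$ be the central projection which equals $e(z)$ at $z$ and vanishes elsewhere. We put $\rho=\rho_0$. Then $\rho B\cong\cQ$.

\begin{Lem}\label{LemRoot}
We have $\rho M_k\rho=\rho B\otimes N_k$, where $N_k=(\rho B)'\cap\rho M_k\rho$ has dimension $C_k$.
\end{Lem}

\begin{proof}
The bimodule $\rho_zM$ is the finite sum of the $\rho_zM\rho_{z'}$. The latter is a sum of copies of $e(z)De(z')$, one for each common neighbour of $z$ and $z'$. Since $D$ is simple, multiplication identifies $e(z)De(z')\otimes_Be(z')De(z'')$ with $e(z)De(z'')$. Hence $\rho M_k\rho$ is a sum of copies of the bimodule $\rho B$, one for each closed walk of length $2k$ at $0$. Its central vectors therefore form a space of dimension $C_k$, which generates it over $\rho B$. The product of $\rho B$ and $N_k$ is a tensor product because $\rho B$ is simple.
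\end{proof}

\begin{Def}\label{DefEmbedding}
An \emph{equivariant embedding} of a system $(D,A,e)$ into a system $(D',A',e')$ is an injective unital $^*$-homomorphism $\Phi\colon L\to L'$ with $\Phi(e)=e'$, such that $\Phi\alpha=\alpha\Phi$ on $B$ and $\Phi E=E\Phi$ on $M$.
\end{Def}

\begin{Prop}\label{PropTL}
Consider a sequence of systems and equivariant embeddings, and let $B\subseteq M$ be the limit inclusion. If $B$ is simple, then the inclusion is irreducible, of index $\lambda$, and of Temperley--Lieb type.
\end{Prop}

\begin{proof}
The index is $\lambda$ by Lemma~\ref{LemSquare} and Proposition~\ref{PropIndex}. Let $T\in B'\cap M_k$ and $\epsilon>0$. Choose $T_0$ in the tower of some finite stage, with $\|T-T_0\|<\epsilon$. Let $\rho$ and $N_k$ belong to that stage.

Since $B$ is simple, the $^*$-homomorphism $S\mapsto\rho S$ is injective on $B'\cap M_k$, and hence isometric. In particular $\rho\TL_k$ has dimension $C_k$, so that $N_k=\rho\TL_k$.

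The element $\rho T_0\rho\in\cQ\otimes N_k$ commutes up to $2\epsilon$ with all unitaries of $\cQ$. Averaging over the unitary groups of large matrix subalgebras, we see that it lies within $2\epsilon$ of $N_k$. So there is $S\in\TL_k$ with $\|T-S\|=\|\rho(T-S)\|\leq3\epsilon$. Thus $B'\cap M_k=\TL_k$, and the case $k=1$ gives irreducibility.
\end{proof}

\section{An amalgamated free product}

Write $\cQ$ as the closure of an increasing sequence of unital matrix subalgebras, and choose minimal projections $r_1\geq r_2\geq\cdots$ in them. There is a pure state $\omega$ on $\cQ$ such that $\|r_mar_m-\omega(a)r_m\|\to0$ for all $a$. We put
\[
I=\overline{\textstyle\bigcup_m(1-r_m)\cQ(1-r_m)},\qquad\tilde I=I+\C1\subseteq\cQ.
\]
Then $I$ is a full hereditary subalgebra of $\cQ$, with approximate unit $(1-r_m)_m$. It is AF, with $K_0(I)=\Q$ and scale $\Q\cap[0,1)$.

In this section, $\cC$ is either $\C$ or $C_0(\bZ)$. Let $F$ be a separable nuclear C$^*$-algebra containing $\cC\otimes\tilde I$. We assume that
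\begin{itemize}
\item $\cC=\cC\otimes1$ is central in $F$, and $\cC F=F$,
\item $\cC\otimes I$ is an ideal of $F$,
\item $F$ is the linear direct sum of $\cC$ and a closed ideal $F_0\supseteq\cC\otimes I$.
\end{itemize}

\begin{Prop}\label{PropAmalgam}
The full amalgamated free product $G=F*_{\cC\otimes\tilde I}(\cC\otimes\cQ)$ has the following properties.
\begin{enumerate}
\item $G$ is nuclear.
\item A $^*$-homomorphism on $G$ is injective as soon as it is injective on $F$ and on $\cC\otimes\cQ$.
\item If $h\in\cC$ is a projection, a bounded trace on $hG$ is determined by its restriction to $h\cC\otimes\cQ$.
\item The map $F_0\to G$ is a $KK$-equivalence.
\end{enumerate}
\end{Prop}

\begin{proof}
The algebra $\cC$ is central and nondegenerate in $G$, so $\cQ$ acts on $G$ by multipliers. Note that $f(1-r_m)\in\cC\otimes I$ for $f\in F$.

We first describe a nondegenerate representation $\pi$ of $G$ on a Hilbert space $\mathcal H$ in which $\cC$ acts by a character. Let $N=\pi(\cQ)''$, and let $r\in N$ be the strong limit of the $\pi(r_m)$. Then $r\pi(a)r=\omega(a)r$ for $a\in\cQ$. The projection $1-r$ is the support of the ideal $\pi(\cC\otimes I)$ of $\pi(F)$. So $r$ commutes with $\pi(F)$, and for $f\in F$ we have
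\begin{equation}\label{EqSplit}
\pi(f)=\lim_m\pi(f(1-r_m))+r\pi(f)r
\end{equation}
in the strong topology. The first term lies in $N$. Hence the central support of $r$ in $N$ commutes with $\pi(G)$.

Call $\pi$ \emph{regular} if this central support is $0$, and \emph{singular} if it is $1$. A factor representation is of one of these two kinds. If $\pi$ is regular, then $\pi(G)''=N$. If $\pi$ is singular, then $\mathcal H=\mathcal H_\omega\otimes r\mathcal H$, where $\cQ$ acts through the GNS representation of $\omega$. In that case \eqref{EqSplit} reads
\begin{equation}\label{EqSing}
\pi(f)=n(f)\otimes1+r_\omega\otimes\pi_0(f).
\end{equation}
Here $r_\omega$ projects onto the cyclic vector, $\pi_0$ is the representation of $F$ on $r\mathcal H$, and $n(f)$ depends only on $f$ and on the character of $\cC$. In particular $\pi(G)''=B(\mathcal H_\omega)\mathbin{\bar\otimes}\pi_0(F)''$.

(1) Since $\cQ$ and $F$ are nuclear, every factor representation of $G$ generates an injective factor. So $G$ is nuclear \cite{CE}.

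(2) Let $K$ be the kernel and let $\pi$ be irreducible. We show that $\pi(K)=0$.

Suppose that $\pi$ is regular, and let $\psi$ be a vector state. Its restriction to $\cC\otimes\cQ$ extends to a state $\psi'$ of $G/K$. In both GNS representations, consider the subspace generated from the cyclic vector by $\cC\otimes\cQ$. On it $r_m\to0$ strongly. By \eqref{EqSplit}, this subspace is invariant under $F$, and the action of $F$ on it is determined by that of $\cC\otimes\cQ$. Hence $\psi=\psi'$.

Suppose that $\pi$ is singular, and let $\psi$ be given by a unit vector in $r\mathcal H$. Its restriction to $F$ extends to a state $\psi'$ of $G/K$. The cyclic vector of $\psi'$ is fixed by all $r_m$. So the GNS representation of $\psi'$ is singular, with the same character of $\cC$. Now \eqref{EqSing} shows that $\psi=\psi'$.

In both cases $\psi(K)=0$, and hence $\pi(K)=0$.

(3) A bounded trace $\tau$ on $hG$ restricts to a multiple of $\tr$ on $h\otimes\cQ$. So $\tau(h\otimes r_m)\to0$. In a word in the generators, replace each letter $f\in F$ by $f(1-r_m)$. The new word lies in $h\cC\otimes\cQ$, and by the Cauchy--Schwarz inequality its trace converges to that of the old word.

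(4) Write $\mathcal F=KK^*(\,\cdot\,,Y)$. By split exactness, restriction gives isomorphisms
\[
\mathcal F(F)\cong\mathcal F(F_0)\oplus\mathcal F(\cC),\qquad\mathcal F(\cC\otimes\tilde I)\cong\mathcal F(\cC\otimes I)\oplus\mathcal F(\cC).
\]
The restriction $\mathcal F(\cC\otimes\cQ)\to\mathcal F(\cC\otimes I)$ is bijective, because $I$ is full and hereditary. So the second map in Theorem~\ref{TheoThomsen} is surjective, and its kernel projects bijectively onto $\mathcal F(F_0)$. Therefore $\mathcal F(G)\to\mathcal F(F_0)$ is bijective for every separable $Y$.
\end{proof}

\section{Construction of the systems}\label{SecStep}

We fix rational numbers $0<\sigma_1<\sigma_2<\cdots<1$. Let $V_n$ be the space of rational sequences on $\Z$ which vanish near $-\infty$, and which agree near $+\infty$ with a rational linear combination of $\sigma_1^x,\ldots,\sigma_n^x$.

For any system, taking traces pointwise gives a map $\Tr\colon K_0(A)\to\Q^\Z$. It is injective on $K_0(c_0(\Z,D))=\bigoplus_\Z\Q$. Hence $K_1(A)\cong K_1(A_\infty)$, and there is an exact sequence
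\begin{equation}\label{EqKSeq}
0\to\textstyle\bigoplus_\Z\Q\to K_0(A)\to K_0(A_\infty)\to0.
\end{equation}

\begin{Def}\label{DefRank}
A system has \emph{rank} $n$ if the following conditions hold.
\begin{enumerate}
\item[(a)] $A$ is $\cQ$-stable and in the bootstrap class, and $K_1(A)=0$.
\item[(b)] $\Tr$ maps $K_0(A)$ bijectively onto $V_n$.
\item[(c)] For $x\geq0$ we have $\Tr e(x)=\sum_{a=1}^nc_a\sigma_a^x$, with nonzero $c_a\in\Q$.
\item[(d)] For $T\in L$, the function $x\mapsto\sigma_n^{-x}\Tr T(x)$ extends continuously to $\bN$. Each tracial state of $L$ is given by integrating this function against a finite positive measure on $\bN$.
\end{enumerate}
\end{Def}

\begin{Exa}\label{ExaFirst}
Let $\theta_1$ be an automorphism of $\cD$ which scales the trace by $\sigma_1$. Let $A_1$ consist of the sequences $x\mapsto\theta_1^x(a(x))$ with $a\in C_0(\bZ,\cD)$, and put $e_1(x)=\chi(x)\theta_1^x(p)$. Then $(\cD,A_1,e_1)$ is a system of rank $1$.
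\end{Exa}

In this section and the next, $(D,A,e)$ is a system of rank $n$. We put $\sigma=\sigma_{n+1}$ and $\cC=C_0(\bZ)$, and we choose $\theta\in\mathrm{Aut}(\cD)$ with $\Tr\circ\,\theta=\sigma\Tr$. Our aim is to construct a system of rank $n+1$.

\subsection{A crossed product}

Let $J=\cD\otimes\cK(\ell^2(\Z^2))\otimes D$, with the product trace. Let $m_{jl}$ be the rank one projection at $(j,l)\in\Z^2$. For $g\in C_0(\bZ^3)$, $b\in\cD$ and $f\in A$, define $\Delta(g,b,f)\in\ell^\infty(\Z,\cM(J))$ by
\[
\Delta(g,b,f)(x)=\sum_{j,l\in\Z}g(x-l,j,l)\;\theta^{j-l}(b)\otimes m_{jl}\otimes f(j+l).
\]
We denote the coordinates on $\bZ^3$ by $(i,j,l)$, so that $x=i+l$.

Let $\Lambda$ be the closed span of these elements. It is a C$^*$-algebra, normalized by the translation unitaries $S_\gamma$ of $\ell^2(\Z^2)$. Let $\hat F$ be the closed span of the spaces $\Lambda S_\gamma$, $\gamma\in\Z^2$. The dual action is implemented by multiplication operators on $\ell^2(\Z^2)$, so $\hat F\cong\Lambda\rtimes\Z^2$.

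The algebra $\hat F$ is invariant under the shift in $x$, it is a nondegenerate $\cC$-module, and it contains $\cC\otimes J$ as an ideal. For an algebra $Y$ of sequences with the first two properties, we write $Y(0)$ for its fibre at $x=0$, which equals its fibre at any $x\in\Z$. We put $Y_\infty=Y/c_0(\Z,Y(0))$.

\begin{Lem}\label{LemCrossed}
The algebra $\hat F$ is in the bootstrap class. The inclusion $J\subseteq\hat F(0)$ induces an isomorphism in $K$-theory. Moreover $K_1(\hat F_\infty)=0$, and $K_0(\hat F_\infty)\otimes\Q$ has dimension $n+1$.
\end{Lem}

\begin{proof}
By removing the automorphisms $\theta^{j-l}$, we identify $\Lambda$ with the closed span of the functions $g(i,j,l)\,b\otimes f(j+l)$ on $\Z^3$. Call a product of three sets a \emph{box} if each factor is a point of $\Z$ or an interval $[c,+\infty]$. On the finite points of a box, $j+l$ is constant or runs through a half-line. So if $g$ is the characteristic function of a fixed box, the above functions span a copy of a direct summand of $\cD\otimes A$.

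Refining partitions into boxes, we see that $\Lambda$ is an inductive limit of finite direct sums of such algebras. Hence $\Lambda$ and $\hat F$ are in the bootstrap class. We also see that the fibre of the $C_0(\bZ^3)$-algebra $\Lambda$ at $(i,j,l)$ is $\cD\otimes D$ when $j+l$ is finite, and $\cD\otimes A_\infty$ otherwise.

Stratify $\bZ^3$ according to which coordinates are infinite. The strata are discrete and $\Z^2$-invariant. This gives a finite composition series of $\hat F$. Each subquotient is a direct sum over orbits, and each summand is Morita equivalent to the crossed product of a fibre by a stabilizer.

The two generators of $\Z^2$ move $(i,j,l)$ to $(i,j+1,l)$ and to $(i-1,j,l+1)$. The first fixes the points with $j=\infty$, and acts on their fibres by $\theta^{-1}\otimes\beta^{-1}$. The second fixes the points with $i=l=\infty$, and acts on their fibres by $\theta\otimes\beta^{-1}$. Each stabilizer is generated by those of the two generators which it contains.

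By (a), (b) and \eqref{EqKSeq}, we have $K_1(A_\infty)=0$, and $\beta$ acts on $K_0(A_\infty)\cong\Q^n$ with eigenvalues $\sigma_1,\ldots,\sigma_n$. So the two automorphisms above have eigenvalues $(\sigma\sigma_a)^{-1}$ and $\sigma/\sigma_a$, all different from $1$. By the Pimsner--Voiculescu sequence, an orbit with nontrivial stabilizer contributes no $K$-theory.

Over $x=0$ there is one free orbit, and it gives the ideal $J$. Over $x=\infty$ there are two, namely $\{\infty\}\times\Z\times\Z$ and $\Z\times\Z\times\{\infty\}$. Their fibres are $\cD\otimes D$ and $\cD\otimes A_\infty$. The lemma follows.
\end{proof}

\subsection{The next system}

Consider the projection
\[
P=\sum_{j,l\geq0}\theta^{j-l}(p)\otimes m_{jl}\otimes e(j+l)\in\cM(J).
\]
Because $\sigma_a<\sigma<1$, it has finite rational trace
\begin{equation}\label{EqTrP}
\Tr(P)=\sum_{a=1}^n\frac{c_a}{(1-\sigma\sigma_a)(1-\sigma_a/\sigma)}.
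\end{equation}
As a constant sequence, $P$ is a multiplier of $\hat F$. We put $F_0=P\hat FP$.

This corner is full. Indeed, since $e$ generates $A_+$, the ideal generated by $F_0$ contains all $\Delta(g,b,f)$ with $g$ supported in $\{j,l\geq0\}$. The translates of these elements span a dense subspace of $\Lambda$.

The algebra $PJP$ is AF, with $K_0$-group $\Q$ and scale $\Q\cap[0,\Tr P)$. By \cite{Ell} we may identify it with the algebra $I$ of the previous section, and then $\Tr=\Tr(P)\tr$ on $I$. Let $R$ be the II$_1$ factor generated by $\cQ$. Since $\tr(r_m)\to0$, we have a unital embedding $\cM(I)\subseteq R$. Thus $F_0\subseteq\ell^\infty(\Z,R)$. We define
\[
F=F_0+\cC\otimes1,\qquad G=C^*(F,\,\cC\otimes\cQ)\subseteq\ell^\infty(\Z,R).
\]
These algebras are invariant under the shift.

At a fixed $x$, each element of $F_0$ is a norm limit of operators supported on sets where $l$ is bounded above. So it is not a nonzero multiple of $P$, and $F_0\cap\cC=0$. Hence $F$ satisfies the assumptions of the previous section, and so does $F(0)$, with $\C$ in place of $\cC$. By Proposition~\ref{PropAmalgam}(2), the algebras $G$ and $G(0)$ are the corresponding amalgamated free products.

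\begin{Not}
If $Y$ is an algebra of sequences, $Y^\theta$ denotes the algebra of sequences $x\mapsto(\theta^x\otimes\id)(a(x))$ with $a\in\cD\otimes Y$. It is isomorphic to $\cD\otimes Y$, and it is shift invariant when $Y$ is. Define a $^*$-homomorphism $\varphi\colon A\to\hat F^\theta$ by
\[
\varphi(f)(x)=\sum_{\substack{i,j,l\geq0\\ i+l=x}}\theta^x(p)\otimes\theta^{j-l}(p)\otimes m_{jl}\otimes f(j+l).
\]
It maps $B=eAe$ into $F_0^\theta\subseteq G^\theta$. We put
\[
D'=\cD\otimes G(0),\qquad A'=G^\theta,\qquad e'=\varphi(e),
\]
and give $D'$ the trace $\Tr\otimes\Tr(P)\tr$.
\end{Not}

If $f$ is a matrix over $B$ with trace sequence $k$, then $\varphi(f)$ has trace sequence
\begin{equation}\label{EqTrace}
k'(x)=\sum_{l=0}^x\sigma^{x-l}\sum_{j\geq0}\sigma^jk(j+l)\qquad(x\geq0).
\end{equation}

\begin{Lem}\label{LemFull}
For every nonzero $f\in B$, the element $\varphi(f)$ generates $A'_+$ as an ideal.
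\end{Lem}

\begin{proof}
We work in $\cD\otimes G\cong A'$. Choose $z$ with $f(z)\neq0$. Multiply $\varphi(f)$ by
\[
p\otimes\chi\otimes\bigl(\theta^z(p)\otimes m_{z0}\otimes e(z)\bigr)\in\cD\otimes\cC\otimes I.
\]
The term $(i,j,l)=(x,z,0)$ occurs in $\varphi(f)(x)$ for every $x\geq0$. So the product is $p\otimes\chi\otimes c$ for a nonzero $c\in I$. Since $\cD\otimes\cQ$ is simple, the ideal contains $\cD\otimes\chi\otimes1$. Finally, $\chi\otimes1$ is the unit of $\chi G$.
\end{proof}

\begin{Prop}\label{PropStep}
The triple $(D',A',e')$ is a system of rank $n+1$.
\end{Prop}

\begin{proof}
By Proposition~\ref{PropAmalgam}(1) and (4) and Lemma~\ref{LemCrossed}, $G$ is in the bootstrap class. So is its direct summand $G(0)$. The same results show that $I\subseteq G(0)$ induces an isomorphism in $K$-theory.

A nonzero $^*$-homomorphism on $G(0)$ is injective on $\cQ$, hence on $I$, hence on $F(0)\subseteq\cM(I)$. By parts (2) and (3) of Proposition~\ref{PropAmalgam}, $G(0)$ is therefore simple with a unique tracial state. Theorem~\ref{TheoAF} gives $\cQ\otimes G(0)\cong\cQ$, so that $D'\cong\cD$. The trace of $D'$ maps $K_0(D')$ onto $\Q$ by \eqref{EqTrP}. Together with Lemma~\ref{LemFull} for $f=e$, this shows that we have a system. We now check the conditions of Definition~\ref{DefRank}.

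By \eqref{EqTrace},
\[
\Tr e'(x)=\sum_{a=1}^n\frac{c_a}{1-\sigma\sigma_a}\cdot\frac{\sigma^{x+1}-\sigma_a^{x+1}}{\sigma-\sigma_a}.
\]
The coefficients of the $\sigma_a^x$ are nonzero, and that of $\sigma^x$ is $\Tr(P)>0$. This is (c).

The maps $F_0\to G$ and $F_0(0)\to G(0)$ induce isomorphisms in $K$-theory. By the five lemma, so does $(F_0)_\infty\to G_\infty$. By Lemma~\ref{LemCrossed}, we get $K_1(A'_\infty)=0$, which gives (a), and $\dim_\Q K_0(A'_\infty)=n+1$.

The trace maps $K_0(A'_\infty)$ to germs of sequences at $+\infty$. The image is shift invariant and contains the germ of $\Tr e'$. So it contains the germs of $\sigma_1^x,\ldots,\sigma_{n+1}^x$. By comparing dimensions, the map is a bijection onto their span. With \eqref{EqKSeq} this gives (b).

A bounded trace on $\chi G$ restricts to $\nu\otimes\tr$ on $C(\bN)\otimes\cQ$, for a finite measure $\nu$. It is determined by $\nu$, by Proposition~\ref{PropAmalgam}(3). In particular, the traces $a\mapsto\tr(a(x))$ have only one cluster point as $x\to\infty$, so they converge. Every bounded trace is then the integral of this family over $\bN$. Since $L'$ is a full corner of $\Mat_3(\cD\otimes\chi G)$, its traces are induced from those of $\chi G$. The twist by $\theta^x$ accounts for the factor $\sigma^{-x}$, and (d) follows.
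\end{proof}

\section{Equivariant embeddings}

For $s=(i,j,l)\in\N^3$ we put
\[
x(s)=i+l,\qquad y(s)=i+j,\qquad z(s)=j+l.
\]
These three numbers determine $s$. They run through the triples allowed by the Clebsch--Gordan rule, so $\varphi$ is a weighted sum, over all $y$, of the functors of tensoring with the spin $y/2$ representation. According to \cite[Theorem~6.1]{DY}, the module structure of such a functor is a family of unitary matrices subject to a quadratic equation. In the language of \cite{Ocn} it is a biunitary connection, and its entries are $q$-$6j$ symbols \cite{KR}. We write it down directly, since we need its behaviour at infinity.

\begin{Not}
Call $s,s'\in\N^3$ \emph{adjacent} if $y(s)=y(s')$, $x(s)\sim x(s')$ and $z(s)\sim z(s')$. We define $\kappa$ on adjacent pairs by
\begin{align*}
\kappa\bigl((i,j,l+1),(i,j,l)\bigr)&=\kappa\bigl((i,j,l),(i,j,l+1)\bigr)=\sqrt{[l+1][i+j+l+2]},\\
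\kappa\bigl((i+1,j,l),(i,j+1,l)\bigr)&=-\kappa\bigl((i,j+1,l),(i+1,j,l)\bigr)=\sqrt{[i+1][j+1]}.
\end{align*}
\end{Not}

\begin{Lem}\label{LemConn}
Fix $x,y,z\in\N$. Let $s'$ run through the elements of $\N^3$ with values $(x,y,z\pm1)$, and $s$ through those with values $(x\pm1,y,z)$. Then the two matrices
\[
\Bigl(\frac{\kappa(s',s)}{\sqrt{d_xd_z}}\Bigr)_{s',s},\qquad\Bigl(\frac{\kappa(s,s')}{\sqrt{d_xd_z}}\Bigr)_{s',s}
\]
are square and orthogonal. For a fixed difference $s-s'$, the entry of the first matrix is a function of $s'$. If we set this function equal to zero on the rest of $\Z^3$, it extends to an element of $C_0(\bZ^3)$.
\end{Lem}

\begin{proof}
If there is any row or column, then $x+1=a+c$, $y+1=a+b$ and $z+1=b+c$ for some $a,b,c\in\N$, at most one of which is zero. The rows are those of $(a-1,b,c)$ and $(a,b-1,c-1)$ which lie in $\N^3$. The columns are those of $(a-1,b,c-1)$ and $(a,b-1,c)$ which lie in $\N^3$. When $abc\neq0$, the two matrices are
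\[
\begin{pmatrix}\mu&\mp\nu\\ \pm\nu&\mu\end{pmatrix},\qquad\mu=\sqrt{\frac{[c][a+b+c]}{[a+c][b+c]}},\quad\nu=\sqrt{\frac{[a][b]}{[a+c][b+c]}}.
\]
Explicitly,
\[
\mu^2=\frac{(1-q^{2c})(1-q^{2a+2b+2c})}{(1-q^{2a+2c})(1-q^{2b+2c})},\qquad\nu^2=\frac{q^{2c}(1-q^{2a})(1-q^{2b})}{(1-q^{2a+2c})(1-q^{2b+2c})}.
\]
This shows that $\mu^2+\nu^2=1$, and also gives the continuity. If $a=0$ or $b=0$, only one entry remains, and it is $\mu=1$. If $c=0$, only the upper right entry remains, and $\nu=1$.
\end{proof}

\begin{Prop}\label{PropEmbed}
The map $\varphi\colon B\to B'$ extends to an equivariant embedding $\Phi\colon L\to L'$. The image of any nonzero element of $L$ generates $L'$ as an ideal.
\end{Prop}

\begin{proof}
Put $p(x,y)=\theta^x(p)\otimes\theta^{y-x}(p)\in\cD\otimes\cD$. Let $m_{s's}$ be the matrix unit of $\ell^2(\Z^2)$ given by the last two coordinates of $s'$ and $s$. Since $j-l=y-x$, we have
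\[
\varphi(f)(x)=\sum_{x(s)=x}p(x,y(s))\otimes m_{ss}\otimes f(z(s)).
\]
The projections $p\otimes p$ and $\theta(p)\otimes\theta^{-1}(p)$ have the same trace. Choose a partial isometry $w\in\cD\otimes\cD$ from the first to the second, and put
\[
w_y(x+1,x)=(\theta^x\otimes\theta^{y-x})(w),\qquad w_y(x,x+1)=w_y(x+1,x)^*.
\]
Then $w_y(x,x')$ is a partial isometry from $p(x',y)$ to $p(x,y)$.

For signs $\eta$ and $\ep$, define
\[
U_{\eta\ep}(x)=\sum_{s',s}\frac{\kappa(s',s)}{\sqrt{d_x\,d_{z(s)}}}\;w_{y(s)}(x,x+\ep)\otimes m_{s's}\otimes e(z(s)).
\]
The sum runs over the adjacent pairs with $x(s')=x$, $x(s)=x+\ep$ and $z(s)=z(s')+\eta$. The difference $s-s'$ depends only on $\eta$ and $\ep$. So, by the last assertion of Lemma~\ref{LemConn}, $U_{\eta\ep}$ is the product of an element of $\Lambda^\theta$ and a translation. Thus $U\in\Mat_2(\hat F^\theta)$.

Group the rows of $U(x)$ by the values $y=y(s')$ and $z=z(s')+\eta$, and the columns by $y=y(s)$ and $z=z(s)$. Then $U(x)$ becomes block diagonal. Each block is the first orthogonal matrix of Lemma~\ref{LemConn}, with its columns multiplied by partial isometries onto $p(x,y)\otimes e(z)$. For $f\in B$, both $\varphi(\alpha(f))(x)$ and $\alpha(\varphi(f))(x)$ act on this block by $f(z)$ in the last tensor factor. Here $\varphi$ is applied entrywise. Hence
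\begin{equation}\label{EqIntertwine}
UU^*=\varphi(\alpha(e)),\qquad U^*U=\alpha(e'),\qquad U^*\varphi(\alpha(f))U=\alpha(\varphi(f)).
\end{equation}

For $T\in L$ we put
\[
\Phi(T)=(e'\oplus U)^*\varphi(T)(e'\oplus U).
\]
All values of $e'$ lie under $1\otimes P$, so the entries of $\Phi(T)$ belong to $F_0^\theta\subseteq A'$. By \eqref{EqIntertwine}, $\Phi$ is a unital $^*$-homomorphism from $L$ to $L'$ which extends $\varphi$ and commutes with $\alpha$.

Next let $T\in M$. We compute the entry of $E(\Phi(T))(x)$ at the position $m_{s_1s_2}$, where $x(s_1)=x(s_2)=x$. It vanishes unless $y(s_1)=y(s_2)=y$. In that case, with $z_1=z(s_1)$ and $z_2=z(s_2)$, it equals
\[
\delta^{-1}\sum_{s}\frac{d_{x(s)}}{d_x}\cdot\frac{\kappa(s,s_1)\kappa(s,s_2)}{d_{x(s)}\sqrt{d_{z_1}d_{z_2}}}\;p(x,y)\otimes T(z(s))_{z_1z_2},
\]
where $s$ is adjacent to both $s_1$ and $s_2$. Fix $z\sim z_1,z_2$, and sum over the $s$ with $z(s)=z$. By the orthogonality of the second matrix in Lemma~\ref{LemConn}, the sum of the products $\kappa(s,s_1)\kappa(s,s_2)$ is $d_xd_z$ if $s_1=s_2$, and $0$ otherwise. So only diagonal entries survive, and these are
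\[
\delta^{-1}\sum_{z\sim z_1}\frac{d_z}{d_{z_1}}\;p(x,y)\otimes T(z)_{z_1z_1}=p(x,y)\otimes E(T)(z_1).
\]
This proves that $E\Phi=\Phi E$.

Since $B$ is a full corner of $L$, every nonzero ideal of $L$ meets $B$. The last assertion, and with it the injectivity of $\Phi$, now follows from Lemma~\ref{LemFull}.
\end{proof}

\section{The limit inclusion}

Starting from Example~\ref{ExaFirst}, Propositions~\ref{PropStep} and~\ref{PropEmbed} give systems $(D_n,A_n,e_n)$ of rank $n$, and equivariant embeddings $L_n\to L_{n+1}$. From now on $L$ denotes the inductive limit, $B$ and $M$ its two corners, and $E\colon M\to B$ the limit expectation. As before, $B$ is embedded in $M$ by $\alpha$.

\subsection{K-theory and traces}

\begin{Prop}\label{PropLimitAF}
The algebras $L$, $B$ and $M$ are simple and AF.
\end{Prop}

\begin{proof}
By Proposition~\ref{PropEmbed}, $L$ is simple. By condition (a), it is $\cQ$-stable and in the bootstrap class, with $K_1(L)=0$. Each $L_n$ has a tracial state, so $L$ has one by compactness.

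Consider a tracial state of $L_n$, given by a measure on $\bN$ as in (d). The mass of a point $z\in\N$ can be read off from the trace of $\rho_z$. The mass at infinity can then be read off from the trace of $1$. So $K_0(L_n)$ separates the tracial states of $L_n$, and the same follows for $L$. By Theorem~\ref{TheoAF}, $L$ is AF, and hence so are its corners.
\end{proof}

Let $X$ be the adjacency operator of the half-line, acting on sequences over $\N$. Thus $(Xk)(x)=k(x-1)+k(x+1)$, with $k(-1)=0$. Put
\[
h_n(t)=1+\sigma_n^2-\sigma_nt,\qquad k_n=\Tr e_n.
\]
In \eqref{EqTrace}, the difference $k''(x)=k'(x)-\sigma k'(x-1)$ equals $\sum_j\sigma^jk(j+x)$. Hence $k''(x)-\sigma k''(x+1)=k(x)$, which says that
\begin{equation}\label{EqInverse}
h_{n+1}(X)k'=k.
\end{equation}
In particular $h_{n+1}(X)k_{n+1}=k_n$. Similarly, $h_1(X)k_1$ is the characteristic function of $\{0\}$.

\begin{Prop}\label{PropK}
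There is an isomorphism $K_0(L)\cong\Q[t]$ under which the class in $K_0(L_n)$ with trace sequence $g(X)k_n$ corresponds to $g$. The units of $B$ and $M$ correspond to $1$ and $t$.
\end{Prop}

\begin{proof}
By (b), $K_0(L_n)$ is the space of sequences in $V_n$ which are supported on $\N$. We claim that it is the free $\Q[X]$-module on $k_n$. The submodule generated by $k_n$ contains the characteristic function of $\{0\}$, and this function freely generates the finitely supported sequences. In particular, no nonzero polynomial annihilates $k_n$. Modulo finitely supported sequences, $X$ has the eigenvectors $\sigma_a^x$, with distinct eigenvalues $\sigma_a+\sigma_a^{-1}$. By (c), $k_n$ is cyclic in this quotient. The claim follows.

The connecting map on $K_0$ is given by \eqref{EqTrace}. If it sends $g(X)k_n$ to $\tilde g(X)k_{n+1}$, then \eqref{EqInverse} gives $\tilde g(X)k_n=g(X)k_n$. So $\tilde g=g$. Finally, $\Tr\alpha(e_n)=Xk_n$.
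\end{proof}

\begin{Prop}\label{PropTraces}
\begin{enumerate}
\item If $\sigma_n<q$ for all $n$, then $E$ preserves a tracial state of $M$.
\item If $\sigma_n\to1$, then $L$ has a unique tracial state. On $K_0(L)=\Q[t]$ it is a positive multiple of $g\mapsto g(2)$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) We have $d_x=O(q^{-x})$. So $\tau_n(f)=\sum_xd_x\Tr f(x)$ defines a bounded trace on $e_nA_ne_n$. Since $X$ is symmetric and $Xd=\delta d$, it follows from \eqref{EqInverse} that $\tau_n=h_{n+1}(\delta)\,\tau_{n+1}\circ\varphi$. After normalization, the $\tau_n$ thus define a tracial state $\tau$ on $B$. At each stage we have
\[
\tau_n(E(T))=\delta^{-1}\sum_xd_x\Tr T(x).
\]
Hence $\tau\circ E$ is a tracial state on $M$, and it is preserved by $E$.

(2) Take a tracial state of $L$, and let $s$ be the induced functional on $\Q[t]$. By (d), we have $s(g)\geq0$ whenever $g(X)k_n$ is a nonnegative sequence for some $n$.

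Define polynomials by $u_{-1}=0$, $u_0=1$ and $u_{y+1}=tu_y-u_{y-1}$. The matrix $u_y(X)$ has nonnegative entries, by the Clebsch--Gordan rule. Since $h_{n+1}(X)k_{n+1}=k_n$, the functional $s$ is nonnegative on $u_y$, on $h_{n+1}u_y$ and on $h_{n+1}h_{n+2}u_y$. The coefficients of $h_n$ converge to those of $2-t$. So $s$ is nonnegative on $u_y$, $(2-t)u_y$ and $(2-t)^2u_y$.

Put $a_y=s(u_y)$ and $b_y=s((2-t)u_y)$. Then $b_y=2a_y-a_{y-1}-a_{y+1}$ for $y\geq0$. We have shown that both sequences are nonnegative and concave, so both are nondecreasing. On the other hand,
\[
\sum_{y=0}^Nb_y=a_0-(a_{N+1}-a_N)\leq a_0
\]
for all $N$. Therefore $b=0$, and $a_y=(y+1)a_0=u_y(2)a_0$. So $s(g)=a_0g(2)$ for all $g$, and the normalization $s(1+t)=1$ gives $a_0=1/3$. As $L$ is AF, this determines the trace.
\end{proof}

\subsection{The values of the index}

\begin{Theorem}\label{TheoMain}
For every real $\lambda>4$ there is an irreducible inclusion $B\subseteq M$ of simple unital AF algebras which has index $\lambda$ and is of Temperley--Lieb type. Moreover, one can arrange either of the following.
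\begin{enumerate}
\item The conditional expectation preserves a tracial state of $M$.
\item $B$ and $M$ are the monotracial AF algebras with dimension group $\Q[t]$, positive cone $\{0\}\cup\{g\mid g(2)>0\}$, and order units $1$ and $t$ respectively.
\end{enumerate}
\end{Theorem}

\begin{proof}
The first assertion follows from Propositions~\ref{PropLimitAF} and~\ref{PropTL}, for any choice of the $\sigma_n$. For (1), choose the $\sigma_n$ smaller than $q$ and apply Proposition~\ref{PropTraces}(1). For (2), choose $\sigma_n=n/(n+1)$, and apply Proposition~\ref{PropK}, Proposition~\ref{PropTraces}(2) and Theorem~\ref{TheoAF}.
\end{proof}

\begin{Cor}\label{CorValues}
The finite indices of irreducible inclusions of simple unital AF algebras form the set $\{4\cos^2(\pi/n)\mid n\geq3\}\cup[4,\infty)$.
\end{Cor}

\begin{proof}
No other values occur for inclusions of simple unital C$^*$-algebras \cite{Wat,Izu1}. The values below $4$ are realized by the classical inclusions $C^*(1,e_2,e_3,\ldots)\subseteq C^*(1,e_1,e_2,\ldots)$ of algebras of Jones projections \cite{Jon,GHJ}. The value $4$ is realized by the fixed point algebra of a group of order $4$, acting on $\bigotimes_\N\Mat_4(\C)$ by conjugation with its regular representation. Theorem~\ref{TheoMain} gives the remaining values.
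\end{proof}

\begin{Rem}
The method does not produce inclusions of UHF algebras. At each stage, the traces at the vertices force $K_0$ to contain a free $\Q[t]$-module, and equivariant embeddings preserve this module. We do not know whether $\cQ$ itself has irreducible subalgebras of every index $\lambda>4$.
\end{Rem}

\end{document}
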